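# A finitely presented group with generically undecidable word problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an infinite finitely presented group in which, for every finite generating set, every partial algorithm for the word problem halts only on a set of words of lower density zero. In particular, the word problem is not generically decidable. All earlier examples of groups with generically undecidable word problem were infinitely presented.

## 1. Introduction

Let X be a finite generating set of a group. For a set Y of words in X^{±1}, let d_n(Y) be the proportion of the words of length n that lie in Y. One may count all words or only reduced words; our theorem holds for both conventions. The set Y is *generic* if d_n(Y) → 1. A *partial algorithm* may fail to halt but never gives a wrong answer. The word problem is *generically decidable* if some partial algorithm for it halts on a generic set.

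Kapovich, Myasnikov, Schupp and Shpilrain [KMSS] introduced this notion and showed that classical groups with undecidable word problem, such as Boone's, have generically decidable word problem. Whether this is so for every finitely presented group has remained open; see [CC]. The best results we know are the following.

- There is a finitely presented *semigroup* with generically undecidable word problem [MR].
- There are finitely presented groups whose word problem is undecidable on every set with d_n → 1 *exponentially fast* [GMO].
- Motivated by the problem, Myasnikov and Osin [MO] constructed *Dehn monsters*: infinite recursively presented groups in which no algorithm lists infinitely many distinct elements. Residually finite ones were built by Klyachko and Mongush [KM] and by Khoussainov and Miasnikov [KhM]. Dehn monsters have generically undecidable word problem [CC], but no finitely presented one is known.
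- In a group with undecidable word problem, equality cannot be decided on Y×Y for generic Y [Cav, CC]. This applies also to Boone's group, so it does not give generic undecidability of the word problem.

The infinite finitely presented torsion group recently announced in [OAI] is residually finite, so its word problem is decidable.

**Theorem 1.** *There is an infinite finitely presented group G such that, for every finite generating set of G and every partial algorithm for its word problem, the halting set Y satisfies* liminf d_n(Y) = 0.

**Corollary 2.** *If equality in G is decidable on Y×Y for a set Y of reduced words, then* liminf d_n(Y) = 0.

Problem 1.5(a) of [MO] asks for Corollary 2 with lim in place of liminf, which we do not obtain. Our group is not a Dehn monster, since it contains Thompson's group V.

**Outline.** We define finitely many permutations of binary sequences, one of which stores an arbitrary sequence t_0, t_1, … of elements of V. The main step (Theorem 7) says that a long random word in these permutations can be made trivial by specifying finitely many unused t_k. We also show that certain computably enumerable (c.e.) families of relations follow from finitely many (Lemma 5). A diagonal argument, as in [MO, KM], then kills a word in every c.e. set of positive lower density.

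To kill a word we cut it, cyclically, into K windows. At the end of each window, most of the space is moved into a tiny cylinder. That cylinder follows a known trajectory through the rest of the word. On the way, the inverse of the window is applied inside it, one letter at a time.

We use the infinite repetition trick familiar from Mather [Mat], the functional completeness argument of Maurer and Rhodes [MRh], and the standard method of regeneration times for random walks.

## 2. The generators

### 2.1. Notation

Let Ω be the set of infinite binary sequences that are not eventually periodic. A *region* is a nonempty finite union of cylinders αΩ. An *embedding* is an injection Ω → Ω given by finitely many prefix replacements. A region is *proper* if it is not Ω, and an embedding is proper if its image is. A binary word α also denotes the embedding y ↦ αy and the cylinder αΩ.

The surjective embeddings form Thompson's group V, which is simple and finitely presented [CFP]. It acts transitively on proper embeddings. Let V_U be the subgroup supported in a region U. It is generated by transpositions of arbitrarily small cylinders. Hence V_U and V_{U′} generate V_{U∪U′} whenever U and U′ meet.

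For a permutation g and an embedding f, let ι_f(g) act as fgf⁻¹ on fΩ and trivially elsewhere. Put ι = ι_0.

The cylinders c_m = 001^m0 (m ≥ 0) partition 00Ω. Let ⊕g_m act as ι_{c_m}(g_m) on each c_m and trivially elsewhere. Put ψ(g) = ⊕g. Define x ∈ V by

00y ↦ 001y, 01y ↦ 01y, 10y ↦ 000y, 11y ↦ 1y.

Then xc_m = c_{m+1}, so ψ(g) = ι_{c_0}(g)·xψ(g)x⁻¹.

Fix a computable pairing bijection ⟨m,l⟩. Choose permutations μ and ν, supported in 0 and in 0∪10 respectively and given by computable lists of prefix replacements, such that

μ(c_m c_l y) = c_{⟨m,l⟩}y, ν(c_m 0y) = c_m y, ν(c_m 1y) = 100c_m y.

### 2.2. A machine

A *polynomial* is a group word in variables and constants from V.

**Lemma 3.** *Every function from a finite subset of V^d to V is given by a polynomial.*

*Proof.* Let p ≠ q be points of the subset. The values at p of the polynomials that are trivial at q form a nontrivial normal subgroup, hence all of V. Since V is perfect, taking products of iterated commutators gives polynomials with any prescribed value at p and trivial values at all other points. Multiply these together. ∎

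Enumerate the c.e. subsets 𝓡_0, 𝓡_1, … of V⁶. Take a deterministic counter machine with six output registers in V, each of which it may multiply at each step by a generator of V or its inverse. Let it run forever and *announce* exactly the pairs (e,v) with v ∈ 𝓡_e. An announcement means that the machine is in a special control state, with e in its first counter and v in its registers.

Encode the control states by distinct elements of V and a counter value n by x^n. The state at time m becomes a tuple θ_m ∈ V^d. If b, b′ ∈ V_{c_0} do not commute, then [x^n b x^{-n}, b′] equals [b,b′] for n = 0 and is trivial otherwise. So a polynomial can test a counter for any fixed value. By Lemma 3 there are:

- a polynomial map P with θ_{m+1} = P(θ_m) for all m;
- for each e, a polynomial χ_e with χ_e(θ_m) = τ if a pair (e,v) is announced at time m, and χ_e(θ_m) = 1 otherwise.

Here τ = ι(τ_0) is a fixed involution of V whose support has Bernoulli measure less than 1/8.

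### 2.3. The alphabet

Let Θ_i = ⊕_m θ_{m,i} for 1 ≤ i ≤ d. For a sequence t = (t_k) in V, put T = ⊕_k ψ(t_k). Thus

T(c_k c_l y) = c_k c_l t_k(y).

Choose a finite generating set S_V ∋ τ of V whose elements have supports of measure less than 1/8. Put

S_0 = S_V ∪ {μ, ν, T, Θ_1, …, Θ_d}, S = S_0 ∪ ψ(S_0).

We regard S as a formal alphabet and let F be the free group on S. Each t gives an action of F on Ω. A relation is *t-true* if it holds in this action, and *true* if it is t-true for all t. Elements of V are represented by computably chosen words in S_V.

The operations ι and ψ lift to endomorphisms of F:

- For s ∈ S_V, the element ι(s) lies in V. Every other generator is supported off 11, and we put ι(s) = vsv⁻¹, where v ∈ V agrees with y ↦ 0y off 11.
- For s ∈ S_0, the word ψ(s) is a letter, and we put ψ(ψ(s)) = μ⁻¹ψ(s)μ.

For a proper embedding f we lift ι_f as the composite of ι with conjugation by an element v ∈ V satisfying v∘0 = f.

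With x_k = ι_{c_k}(x), the word Tx_kT⁻¹x_k⁻¹ acts as ι_{c_kc_0}(t_k). Conjugating by an element of V gives a word

ζ_k = v_1Tv_1⁻¹·v_2T⁻¹v_2⁻¹, which acts as ι(t_k).

The parameters v_1, v_2 ∈ V are computable from k.

Finally, each s ∈ S has a computable *table*. This is a partition of Ω into proper cylinders α such that, for all t and y, either s(αy) = α′y or s(αy) = αt_k(y). Here α′ or k is specified by the table. Entries of the second kind occur only for T and ψ(T).

## 3. Finitely many relations suffice

Define D: F∗F(ξ_1,…,ξ_d) → F by D(s) = ψ(s) and D(ξ_i) = Θ_i. Let Σ be the endomorphism of the domain that fixes F and sends ξ to P(ξ). Then D(u) acts as ⊕_m u(θ_m).

Fix v_0 ∈ V with v_0∘0 = 00. Let R_0 be the following finite set of true relations, where s and s′ range over S.

1. The defining relations of V.
2. [ι_0(s), ι_1(s′)] = 1.
3. ιι(s) = v_0ι(s)v_0⁻¹, ιψ(s) = v_0ψ(s)v_0⁻¹, ψψ(s) = μ⁻¹ψ(s)μ, ψι_0(s) = ν⁻¹ψ(s)ν, and ψι_1(s) = ν⁻¹ι_{100}(ψ(s))ν.
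4. s = ι_f(s) for s ∉ S_V, where f has image Ω∖111 and is the identity off 11. Also g = ι_{f′}(g) for g = ψ(s) and g = Θ_i, where f′ has image 0Ω and is the identity on 00.
5. For u ∈ S ∪ {ξ_1,…,ξ_d},

D(u) = ι_{c_0}(u(θ_0))·xD(Σu)x⁻¹. (∗)

An *ι-group* is a quotient H of F in which R_0 holds and to which ι descends.

In such a group ι_f does not depend on the choice of conjugator, by relation 2. For f ∈ V, let ι_f be conjugation by f. Relation 3 gives ι_fι_h = ι_{fh}. So for a proper region U = fΩ, the subgroup H_U = ι_f(H) is well defined. It contains the image of V_U and increases with U. Subgroups belonging to disjoint regions commute.

Each s ∈ S lies in some H_{U_s}, and we can arrange that U_s ∪ U_{s′} ≠ Ω for all s, s′.

An element of H_U is conjugate to its image under ι. Hence H_U embeds in H̄ = H/ker ι, and ι is injective on H̄. If ψ descends to H, then by relation 3 it descends to H̄.

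The two factors in (∗) lie in the commuting subgroups H_{000} and H_{001∪01}. Therefore (∗) holds for every u. In particular,

ι_{c_0}(g) = ψ(g)xψ(g)⁻¹x⁻¹ for all g ∈ F. (∗∗)

It follows that V, and hence τ, normally generates every ι-group.

For each s ∈ S, fix an expression for s as a product of conjugates of τ that is valid in all ι-groups. Write s^{[ξ]} for the result of replacing these occurrences of τ by ξ, taking τ^{[ξ]} = ξ. Thus s^{[τ]} = s and s^{[1]} = 1.

**Lemma 4.** *Let H be an ι-group to which ψ descends. An element of H_U that commutes with V is trivial. Consequently H_U ∩ H_{U′} = 1 if U and U′ are disjoint and U∪U′ ≠ Ω.*

*Proof.* An element of such an intersection commutes with V_{Ω∖U} and V_{Ω∖U′}, and therefore with V. So the second assertion follows from the first.

Suppose ι_f(g) commutes with V. Then ι_h(g) is the same for all proper embeddings h. Apply ψ to ι_0(g) = ι_1(g). Relation 3 gives ψ(g) = ι_{100}(ψ(g)). This element lies in H_0 ∩ H_{100}, so it commutes with V. Now (∗∗) gives ι_{c_0}(g) = 1. ∎

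**Lemma 5.** *Let u be a word in six variables with constants from F, and let 𝓡 ⊂ V⁶ be c.e. There is a finite set R ⊂ F with the following properties.*

*(a) If u(v) = 1 is t-true for all v ∈ 𝓡, then R is t-true.*

*(b) If R holds in an ι-group H to which ψ descends, then u(v) = 1 in H̄ for all v ∈ 𝓡.*

*Proof.* Choose e with 𝓡_e = ι(𝓡). Obtain u′ from u by applying ι to the constants and using the six register coordinates as variables. Put u_s = [u′, s^{[χ_e]}] and R = {D(u_s) : s ∈ S}.

When (e, ι(v)) is announced at time m, we have u_s(θ_m) = [ι(u(v)), s]. At all other times u_s(θ_m) = 1. This proves (a).

For (b), suppose D(q) = 1 in H. By Lemma 4, both factors in (∗) are trivial. Induction gives ι(q(θ_m)) = 1 for every m. Taking q = u_s shows that ι(u(v)) is central in H̄. It is trivial by Lemma 4, so u(v) = 1 in H̄. ∎

Modulo R_0, every composite of two of the maps ι, ψ is conjugate to ι or to ψ. So for every finite R ⊃ R_0, the finitely presented group

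G(R) = F/⟨⟨R ∪ ι(R) ∪ ψ(R)⟩⟩

is an ι-group to which ψ descends. If R is t-true, the action given by t factors through G(R).

### Local rules

Let g be an element of an ι-group H, and let f, f′ be proper embeddings. Write

gf ≐ f′ if g ∈ vH_{Ω∖fΩ} for some v ∈ V with vf = f′.

These rules can be composed and inverted. The rule gf ≐ f′ implies gfh ≐ f′h for every embedding h, and gι_f(γ)g⁻¹ = ι_{f′}(γ) for every γ ∈ H.

Let α be an entry of the table of s, and let {i,j} = {0,1}. Let f be the identity off α and send αy to αjy. The corresponding *table relation* is

s = v·ι_f(v⁻¹s) or s = Z_α Z_{αj}⁻¹ ι_f(s),

according to the kind of entry. Here v ∈ V satisfies vα = α′, and Z_β is a V-conjugate of ζ_k acting as ι_β(t_k). These relations are true. They form finitely many c.e. families with at most five parameters from V.

For a partial sequence t, take the largest ι-group satisfying the table relations and the relations ζ_k = ι(t_k) for k ∈ dom t. Let Γ(t) be its quotient by ker ι. We say that **t kills w** if w = 1 in Γ(t).

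For finite t, this is a c.e. relation between t and w. If t kills w, then so does some finite part of t, and so does every extension of t.

**Lemma 6.** *Let t be total, and work in Γ = Γ(t).*

*(a) Suppose a word β properly extends an entry of the table of s, and s acts on β as the prefix replacement β → β′. Then sβ ≐ β′. Consequently, for each g ∈ Γ, every point has a prefix β with gβ ≐ β′ for some word β′.*

*(b) Suppose gα_i ≐ α_i′ for disjoint cylinders α_1,…,α_r with union B ≠ Ω. Then g ∈ vΓ_{Ω∖B} for any v ∈ V satisfying vα_i = α_i′ for all i.*

*Proof.* The table relations say that s lies in vΓ_{Ω∖αi} or in ι_α(t_k)Γ_{Ω∖αi}. This gives (a).

For (b), use (a) to choose a further cylinder α_0, disjoint from B, with gα_0 ≐ α_0′ and B′ = B∪α_0 ≠ Ω. Since Γ acts on Ω, we may multiply g by an element of V and assume that α_i′ = α_i for 0 ≤ i ≤ r.

Then ι(g) commutes with every V_{1∪0α_i}, and hence with V_{1∪0B′}. Since ι is injective, g commutes with V_{B′}. Also g ∈ Γ_{Ω∖α_0}. Conjugating by an element of V_{B′} that maps α_0 onto B gives g ∈ Γ_{Ω∖B}. ∎

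## 4. The group

A *step list* 𝓛 is a finite list of words in S^{±1}, with repetitions allowed, that contains every letter of S^{±1} and three copies of the empty word. Let w_n be the product of n independent, uniformly chosen entries, called *steps*.

**Theorem 7.** *For every step list and every finite partial sequence t, the probability that some finite extension of t kills w_n tends to 1 as n → ∞.*

We prove this in Sections 5 and 6. First we deduce Theorem 1.

### 4.1. Construction

Effectively list all pairs (𝓛_j, E_j), j ≥ 1, consisting of a step list and a c.e. set of words in S^{±1}. Let each pair occur infinitely often.

After stage j we will have a finite set I_j of indices, some of which are called *bits*. For each assignment σ of values in {1, τ_0} to these bits, we will have a partial sequence t^σ with domain I_j that extends σ. Start with I_0 = ∅.

At stage j, search for the following:

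- an integer n_j ≥ j;
- a set A_j of products of n_j steps from 𝓛_j, of probability greater than 1 − 1/j;
- for each w ∈ A_j and each σ from stage j−1, a finite extension t^{σ,w} of t^σ that kills w.

The search terminates by Theorem 7. Extend all the t^{σ,w} by 1's to a common finite domain containing j−1. Choose new bits outside this domain, together with a surjection from their assignments onto A_j. We say that such an assignment *selects* the corresponding word.

Each new entry of t^{σ,w} is now a function of the old and new bits. By Lemma 3 it is a polynomial in them. Using fresh indices for constants and partial products, we can express this by finitely many defining equations of the forms t_k = v and t_k = t_lt_m. This determines I_j and the new sequences t^σ.

Now list the following relations.

- The table relations.
- ζ_k = ι(v) and ζ_k = ζ_lζ_m, for the defining equations above.
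- For each bit m, writing β = ζ_m and β′ = τζ_m: the relations s = s^{[β]}s^{[β′]} and [s^{[β]}, s′^{[β′]}] = 1 for all s, s′ ∈ S.
- If E_j meets A_j, let w be the first word of A_j enumerated in E_j. Choose an assignment σ of the stage-j bits that selects w, and list ζ_m = ι(σ_m) for these bits.

These are finitely many c.e. families, each with at most six parameters from V. Let R be the union of R_0 and the finite sets supplied by Lemma 5. Put

**G = G(R)**, Γ = G/ker ι.

All the listed relations hold in Γ.

Call an assignment ω of all the bits *permitted* if it agrees with the values chosen in the last item. Such assignments exist, since each bit is prescribed at most once. For permitted ω, all the listed relations are t^ω-true. Hence G acts on Ω and contains V. So G is infinite. It is perfect because V normally generates it.

**Lemma 8.** *If t^ω kills w for every permitted ω, then w = 1 in G.*

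*Proof.* **Decomposing Γ.** Fix a bit. The subgroups A = ⟨s^{[β]} : s ∈ S⟩ and A′ = ⟨s^{[β′]} : s ∈ S⟩ commute and generate Γ. They are therefore the normal closures of β and β′.

Both β and β′ lie in some Γ_U, so they are conjugate to their images under ι. Hence A and A′ are ι-invariant. Their intersection is central and ι-invariant, so it is trivial by Lemma 4. Thus Γ = A×A′.

Direct decompositions of a perfect group have common refinements. So any finite set of bits gives a decomposition Γ = ∏_σ Γ^σ into ι-invariant factors. Here Γ^σ is isomorphic to the quotient of Γ by the relations ζ_m = ι(σ_m).

For an assignment ω of all bits, consider the direct limit of these quotients. The map ι is injective on it. If ω is not permitted, then τ = 1 in the limit, so the limit is trivial. If ω is permitted, the limit is a quotient of Γ(t^ω).

**Rewriting w in one factor.** Write w = s_n⋯s_1, and let ω be permitted. By Lemma 6(a), there are arbitrarily small cylinders α_0,…,α_n = α_0 with s_iα_{i−1} ≐ α_i in Γ(t^ω). Choose v_i ∈ V of small support with v_iα_0 = α_i, taking v_0 = v_n = 1.

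Choose a proper region U_i that contains U_{s_i} and the supports of v_{i−1} and v_i, and properly contains α_0. By Lemma 6(b), the element h_i = v_i⁻¹s_iv_{i−1} lies in Γ(t^ω)_{U_i∖α_0}.

These finitely many facts, together with w = 1, already hold in Γ^σ for a finite part σ of ω. By compactness, we can choose one finite set of bits such that each Γ^σ is either trivial or has such data.

**Lifting to G.** For each proper region U, the map G_U → Γ_U is an isomorphism, and Γ_U = ∏_σ (Γ^σ)_U. So every g ∈ G_U has components g^σ ∈ G_U. They are unchanged when U is enlarged.

Since U_s ∪ U_{s′} is proper, components of generators belonging to different σ commute. Therefore w = ∏_σ s_n^σ⋯s_1^σ in G.

Fix σ with Γ^σ nontrivial. Computing in G_{U_i} gives

(v_i^σ)⁻¹s_i^σv_{i−1}^σ = h_i^σ ∈ G_{U_i∖α_0}.

Hence s_n^σ⋯s_1^σ lies in G_{Ω∖α_0}. Its image in Γ is trivial, so it is trivial. ∎

### 4.2. Proof of Theorem 1 and Corollary 2

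Let X be a finite generating set of G, and first count all words. Since G is perfect, it has a relator of odd length. So for a large even k, each of the finitely many elements 1 and s^{±1} is represented by many X-words of length exactly k. We can therefore translate the X-words of length k, one by one, into a step list 𝓛.

Let E be a c.e. set of X-words that are nontrivial in G. Let Ẽ be the c.e. set of S-words equal in G to a member of E. For infinitely many j we have (𝓛_j, E_j) = (𝓛, Ẽ).

If Ẽ met A_j for such a j, then one of its words would be killed by every t^ω with ω permitted. By Lemma 8 that word would be trivial in G, a contradiction. Hence d_{kn_j}(E) < 1/j.

The trivial words have density tending to zero, since G contains V and is nonamenable [Kes]. Taking E to be the set of words on which a given algorithm answers "nontrivial" proves the theorem when all words are counted.

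Now count reduced words. The reduced form of a random word of length n is distributed as a mixture of uniform measures on spheres, and the weight of each fixed sphere tends to zero. A halting set of positive lower density among reduced words would therefore give one among all words.

For the corollary, let E consist of the words u⁻¹v such that the algorithm declares the reduced forms of u and v unequal. Then d_{2n}(E) ≥ (liminf d_m(Y))² − o(1). Since k is even, the bound above applies. ∎

## 5. The structure of a random word

Fix 𝓛 and t as in Theorem 7, and let C_0 be the maximal length of a step. Sequences written with commas are listed in the order in which they act.

### 5.1. Unknowns

Reserve disjoint triples of indices outside dom t for the *unknowns*

z_0, z_1, z_2, …; λ_1, λ_2, λ_3; e_s (s ∈ S^{±1}), e_*, π_1, π_2.

Give all other indices outside dom t the value 1.

The value of an unknown will be a permutation z with z² = 1. Each transposed pair {y, zy} misses one of the cylinders C_1 = 0, C_2 = 10, C_3 = 11. Sorting the pairs by the first cylinder they miss gives z = z^{(1)}z^{(2)}z^{(3)}, where the *piece* z^{(i)} fixes C_i pointwise. Assign the three pieces to the reserved indices k_1, k_2, k_3.

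Let u_i ∈ V agree with y ↦ 0y off C_i. Then the word ẑ = ∏_i u_i⁻¹ζ_{k_i}u_i represents z.

### 5.2. An auxiliary action

Let Λ be the free product of three groups of order two, with generators λ_1, λ_2, λ_3. Choose points p_0, p_1, … ∈ 1Ω, no two of which have a common tail.

A *block* is an element (p,λ) of Ω×Λ. It has *class a* if p has a common tail with p_a. Put o_a = (p_a, 1).

A *state* is a nonempty finite sequence of blocks. Its first block is the *top* and its last block is the *root*. A state is *a-capped* if it has at least two blocks and its top is o_a.

Prefix operations act on the Ω-coordinate of the top. The unknowns act as follows.

- λ_i multiplies the Λ-coordinate of the top on the left.
- z_a interchanges y and o_ay whenever y is not a-capped, and fixes all remaining states. We call the move y ↦ o_ay a *push*.
- The other unknowns act trivially.

The tables now define an action of F on states. The computation of ζ_k in Section 2.3 remains valid, so each word ẑ acts as z.

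A *run* follows a state along a word in letters and unknowns. A *query* at y is an application of an unknown, or of one of its pieces, to y. Thus a letter acting by αy ↦ αt_k^{±1}(y), with k reserved, makes a query at y. Each letter makes at most one query.

An *exit* is a query of z_0 at the one-block state o_0. A run that starts at (p_0,λ) and has no exit remains a run when any fixed state is placed underneath it.

**Lemma 9.** *If ℓ ∈ Λ is long enough, the run from (p_0,ℓ) along an infinite sequence of independent steps has an exit with probability at most 1/4. The same holds for the run from (p_0,ℓ⁻¹) along inverse steps.*

*Proof.* Right multiplication of the Λ-coordinate of the root commutes with the action. Call a state *low* if some word u of length at most C_0 takes it to a one-block state. Choose u to depend only on the orbit of the state under right multiplication.

For each i, spell the sequence u, λ̂_i by one-letter steps. Pad it with empty steps to a fixed length b, the same for all u and i. Call these three sequences *kicks*.

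Whenever the state is low at a boundary between steps and no round is in progress, start a *round* consisting of the next b steps. Exits and changes of the root occur only during rounds. Given the past, a round is a kick with probability q = 3|𝓛|^{-b}.

Condition on the whole sequence of steps, but forget which of the three kicks was used in each kick round. This determines the states at all round boundaries up to right multiplication. The forgotten choices are independent and uniform. After k kicks, the Λ-coordinate of the root has the form

g_kλ_{i_k}⋯g_1λ_{i_1}g_0ℓ,

with the g's fixed. It takes any given value with probability at most ρ^k. Here ρ < 1 is the norm of (λ_1+λ_2+λ_3)/3 in the regular representation [Kes].

Thus round j occurs and starts at a given Λ-coordinate with probability at most (1−q+qρ)^{j−1}. An exit during round j requires this coordinate to lie within distance bC_0 of 1. It also requires j ≥ |ℓ|/(bC_0). Summing over j gives a bound that tends to zero as |ℓ| → ∞.

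The inverses of the steps also form a step list, which gives the second assertion. ∎

Fix such an ℓ.

### 5.3. Marks

A *label of size r* is a product of r factors from {λ_1λ_2, λ_1λ_3}. There are 2^r distinct labels of size r. For positive sizes, no label is trivial or is the inverse of a label.

A *mark* is a sequence

ℓ, z_0, κ, Φ, κ′, z_0, ℓ,

where κ and κ′ are labels and Φ is the *body*. We use the following types. The parameters r, K ≥ 100 and r′ will be chosen later.

| Type | Label size | Body |
|---|---|---|
| blank | 1 | empty |
| work | r | e_s, ψ(s), e_s for each s ∈ S^{±1} in turn |
| probe a (1 ≤ a ≤ K) | r′ | z_a, π_1, π_2, e_* |

The letters of ψ(s) fix every state whose top has Ω-coordinate p_0, and make no queries there.

Spell each mark by one-letter steps, replacing each unknown z by ẑ. Use two of the empty steps as opening and closing brackets. Use the third to pad all marks of a given type to the same length. The brackets prevent occurrences from overlapping.

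Arrange the n random steps in a circle. The resulting cyclic word is the *literal word*. Replacing every spelled mark by the mark itself gives the *ideal word*.

The *forward run* of a mark starts from (p_0,ℓ) at the end of the mark and follows the ideal word around to its beginning. The *backward run* starts from (p_0,ℓ⁻¹) at the beginning and follows the inverse word around to its end. The mark is *good* if neither run has an exit.

**Lemma 10.** *Suppose the forward run of a mark k reaches a good mark i ≠ k without an exit. Then both symbols z_0 of i push. From then on, the run is the forward run of i with a fixed state underneath. In particular it has no exit. The same holds for backward runs.*

*Proof.* Suppose the top is o_0 just before the first z_0 of i. Retracing our path gives the backward run of i, placed on the remaining blocks, if there are any. That run has no exit, so those blocks are still present at the end of k. But the state there is the single block (p_0,ℓ). So there are no remaining blocks. The backward run of i then continues into k and exits at its last z_0, a contradiction.

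Therefore the first z_0 pushes and is not an exit. After κ, Φ, κ′ the top is not o_0, so the second z_0 also pushes. The rest follows because i is good. ∎

It follows that changing the labels of a good mark does not change which marks are good. So, **conditional on everything else, the labels of the good marks are independent and uniform.**

For a mark i, let N_i^+(u) count the good blank marks contained in the u steps after it. Define N_i^-(u) in the same way using the steps before it. Here u is at most the number of steps outside i. Call i *M-regular* if it is good and N_i^±(u) ≥ cu for all u ≥ M. The constant c comes from the next lemma.

**Lemma 11.** *There are c > 0 and a function ε(M) → 0, independent of r, K and r′, with the following property. Fix a type, let q be its probability of occurrence at a given position, and let J be an arc forming a fixed positive proportion of the circle. With probability at least 1 − ε(M) − o(1), at least q|J|/4 M-regular marks of that type begin in J.*

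*Proof.* An exit along the ideal word forces an exit along the literal word, because passing from o_0 to o_0o_0 requires one. So we may use Lemma 9.

Consider the event that a mark of the given type begins at a given position and that neither of its literal runs exits within h steps. This has probability at least q/2. These events have finite range of dependence, so they satisfy the law of large numbers.

The conditional probability that a first exit occurs after more than h steps tends to zero as h → ∞, uniformly in n. By Markov's inequality, with probability 1 − o(1) at least q|J|/3 good marks of the type begin in J.

In a two-sided infinite sequence of independent steps, consider the blank marks whose literal runs never exit. By Lemma 9 and the ergodic theorem they have a positive density, which we call 2c.

Given a mark i on the circle, embed the remaining steps in such an infinite sequence. If i is good, Lemma 10 shows that all such blank marks among the remaining steps are good on the circle. So the conditional probability that i is good but not M-regular is at most some ε_0(M), where ε_0(M) → 0 independently of the type.

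By Markov's inequality, with probability at least 1 − 12ε_0(M) there are at most q|J|/12 such marks in J. ∎

### 5.4. Rays

Let *gate a* be the first M′-regular probe of type a that begins in [(a−½)n/K, an/K). Gates are indexed modulo K. *Window a* is the arc from gate a to gate a+1. For large n its length lies between n/(3K) and 2n/K. The two *zones* are the arcs [0.1n, 0.3n] and [0.7n, 0.9n].

Delete the symbol z_a from each gate a. From the place of the deleted symbol, start two runs at the one-block state o_a:

- the *forward ray*, which ends at the body of gate a−2;
- the *backward ray*, which ends at the body of gate a−1.

As in Lemma 10, a ray pushes at both symbols z_0 of each good mark that it crosses. The blocks lying under the second push are never on top again.

An *event* on a ray is either a query outside the good marks, or a visit to the body of a good mark other than its starting gate. Its *state* is the queried state or the state at that body. A good probe that is not a gate gives two events, one before and one after its push by z_a. The number of events per step is bounded.

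Two states are *comparable* if one is an initial segment of the other, read from the top. An event is *isolated* if its state is incomparable with the state of every other event on every ray.

A good work mark in a zone is *usable* if its body event is isolated on every forward ray that reaches it after at least 0.05n steps.

**Lemma 12.** *For each η > 0 the parameters can be chosen so that, for all large n, the following hold with probability at least 1−η: the gates exist, all events at gates are isolated, and each zone contains at least 2C_0n/K usable marks.*

*Proof.* Condition on everything except the labels of the good marks. The state of an event consists of:

- blocks created between good marks, which do not depend on the labels;
- one block for each good mark crossed, or two for a probe that is not a gate, recording its labels;
- at a body event, the blocks created so far in that mark;
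- the root, which has class a and records one label of the starting gate a.

Backward rays record the inverses of labels. The number of blocks and their classes do not depend on the labels.

Let y be the state at the body of a mark i, reached after at least n/(3K) steps. Let y′ be the state of another event. Below, C(M) denotes a constant independent of r, K and r′.

**Case A: the states lie on the same ray and have the same length.** Later events have longer states, so y′ occurs earlier, say u steps before i. It does not depend on the labels of i or of the blank marks in between. If i has label size r_i, then

Pr(y = y′) ≤ 2^{−r_i−N_i(u)},

where N_i is taken in the direction opposite to the ray. For M-regular i, the sum over y′ is at most C(M)2^{−r_i}.

For a given earlier query, the condition y = y′ is the same on all rays in that direction which contain both events. Indeed, the blocks created up to the preceding good mark are common to y and y′. So the bound holds simultaneously for these rays.

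**Case B: all other pairs.** Let y_0 be the shorter state, taking y′ in case of a tie. Suppose y_0 contains m blocks from good blank marks. Align the two states at the top.

Suppose first that one of these blocks faces the block from the same mark. If the rays have opposite directions, the two blocks differ. If they have the same direction, they are different rays, since we are not in Case A. Then the root of one faces the class-0 block created at that gate by the other. In either case the states are incomparable.

Now suppose this does not happen. The root of y_0 faces a block that either has a different class or is independent of the label in that root. They agree with probability at most 2^{−r′}, and this involves no blank labels.

Fix all nonblank labels. The m blank blocks give m conditions, each of probability at most ½. Each condition involves at most two blank marks, and each mark appears in at most two conditions. So at least m/3 of the conditions are independent. Hence

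Pr(y and y′ are comparable) ≤ 2^{−r′−m/3}.

Since gates are M′-regular, the terms with y_0 = y′ sum to at most 2K·C(M′)2^{−r′}. When y_0 = y, the number m is at least a constant multiple of n/K, so those terms sum to o(1).

**Choice of parameters.** Make the following choices in order, each quantity being small compared with η.

1. Choose M with ε(M) small.
2. Choose r with C(M)2^{−r} small. This fixes the probability q of a work mark.
3. Choose K ≥ 100 with 2C_0/K < q/40.
4. Choose M′ with Kε(M′) small.
5. Choose r′ with K³C(M′)2^{−r′} small.

By Lemma 11, with high probability the gates exist and each zone has at least qn/20 M-regular work marks. Each such mark is unusable with conditional probability at most

C(M)2^{−r} + 2K²C(M′)2^{−r′} + o(1).

By Markov's inequality, with high probability at least half of them are usable. A union bound handles the fewer than K² events at gates. ∎

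## 6. Proof of Theorem 7

Fix a word w satisfying the conclusions of Lemma 12. We give the unknowns values in V so that the resulting total sequence t′ kills w.

### 6.1. Coding states by cylinders

The rays involve finitely many blocks. Include among these the blocks of all queried states and of their images under the queried unknowns.

For large L, each such block (p,λ) of class a has a unique expression p = p̄·p_a[L,∞), where p_a[L,∞) is the tail after L symbols. Code the block by p̄ followed by a fixed-length binary code for λ. Code a state y by the concatenation [y] of the codes of its blocks.

Take L so large that:

- distinct blocks have disjoint cylinders, so incomparable states have disjoint cylinders;
- every prefix operation used on the rays takes place strictly inside p̄;
- all the code cylinders are disjoint from c_m for large m.

For j modulo K, let *trajectory j* follow the forward ray from gate j+1 to gate j−1. At the symbol e_* of that gate, let it switch to the reverse of the backward ray from gate j. It thus crosses every window except window j.

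Put m_a = [o_a]. For j ≠ a, a−1, let f_{a,j} be the code of the state of trajectory j at the deleted symbol z_a. Put f_{a,a} = f_{a,a−1} = m_a. Let Q_a be the union of these K−1 disjoint cylinders. It is a proper region, since it lies in 1Ω.

Let W_a be the literal word between ẑ_a in gate a and ẑ_{a+1} in gate a+1. As an exception, let W_0 = W_K begin after π̂_1, π̂_2. Once the unknowns have values, w is conjugate in Γ(t′) to

π_2π_1·w_0, where w_0 = z_K W_{K−1} z_{K−1} ⋯ W_1 z_1 W_0.

### 6.2. Scheduling the inverses of the windows

For each j, choose a zone at distance at least 0.05n from windows j−1 and j. This is possible because K ≥ 100.

The word W_j has at most 2C_0n/K letters. Assign the letters of W_j⁻¹, in order of action, to successive usable marks of this zone. Give each assignment its own cylinder c_m, with m large.

Consider one work mark and one letter s. Let I be the set of indices m of the assignments of s to this mark. Put

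ψ_I(s) = ψ(s)∏_{m∈I} ι_{c_m}(s)⁻¹.

Iterating (∗∗) gives

ψ(s) = ∏_{m<N} ι_{c_m}(s)·x^Nψ(s)x^{-N}.

Take N > max I. It follows that ψ_I(s)c_m ≐ c_m for m ∈ I. It also follows that ψ_I(s) = x_Iψ(s)x_I⁻¹, where x_I ∈ V is x^{|I|} followed by a suitable permutation of c_0,…,c_{N−1}. For empty I, put x_I = 1.

Obtain W_a′ from W_a by conjugating every letter of each such subword ψ(s) by the corresponding x_I. A letter s of W_j⁻¹ then corresponds to a factor v⁻¹sv of (W_j′)⁻¹, with v ∈ V. These elements v depend only on the schedule, not on the values of the unknowns.

### 6.3. The values of the unknowns

Each value is the identity outside the sets specified below.

- λ_i interchanges [(p,λ)] and [(p,λ_iλ)] whenever both blocks have been coded.
- For a = 0, and for those a > K that are queried, z_a interchanges y and [o_a]y for all y outside [o_a]. The remaining z_a with a > K are trivial.
- For 1 ≤ a ≤ K, z_a interchanges y and m_ay for all y outside Q_a.
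- e_* interchanges, for each j, the codes of the forward and backward states of trajectory j at gate j−1.
- Consider an assignment to trajectory j of a letter s, with factor v⁻¹sv and cylinder c_m. If α is the code of the state of trajectory j at that body, let e_s interchange αy and c_mv(y).
- π_1 and π_2 will be chosen at the end. Their supports will lie in B = m_KQ_K ∪ ⋃_{j≠K,K−1} f_{K,j}Ω.

Isolation makes e_* and the e_s well defined.

We check that these values reproduce the auxiliary action along the rays, apart from the intended changes. For λ_i and for z_a with a = 0 or a > K, this is immediate. For e_* and e_s, it follows from isolation and the choice of the cylinders c_m.

Now let 1 ≤ a ≤ K. A queried state of z_a that is not a-capped has code disjoint from Q_a, by isolation. Every a-capped event state has the form o_ay, where y is an earlier queried state of z_a that is not a-capped. So z_a gives the required answers.

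The same observation shows that B is disjoint from the codes of all event states outside gate K. It is also disjoint from m_a for a ≠ K. Hence π_1 and π_2 do not disturb any trajectory within the words W_a.

The pieces of each unknown also give the required answers, because coding preserves membership in C_1, C_2 and C_3.

From now on we work in Γ(t′). By Lemma 6(a), each move along a trajectory gives a rule ≐ between the corresponding codes. In a work body we have

e_sψ(s)e_s = (e_sψ_I(s)e_s)·∏ ι_α(v⁻¹sv),

where the product runs over the assignments of s to that mark. The first factor fixes the current code of every trajectory, in the sense of ≐.

Moving the other factors to the beginning of their window gives

W_a′ f_{a,j} ≐ f_{a+1,j} (j ≠ a), W_a = W_a′ ∏_{j≠a} ι_{f_{a,j}}(γ_{a,j}).

By the schedule, the product of the elements γ_{a,j} along trajectory j is (W_j′)⁻¹.

### 6.4. Cancellation

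Choose embeddings h_a with image Ω∖Q_a. Define v_a ∈ V by

v_ah_a = h_{a+1}, v_af_{a,j} = f_{a+1,j} (j ≠ a).

By Lemma 6(b), W_a′ = v_a ι_{h_a}(δ_a) for some δ_a ∈ Γ(t′).

Neither zone contains gate K. Moreover, every gate a within the zone chosen for j satisfies z_af_{a,j} = f_{a,j}. So, in the product w_0, we can collect all the factors γ_{a,j} at the beginning of one window b = b(j). Together they give

ι_{f_{b,j}}((W_j′)⁻¹) = ι_{f_{b,j}h_j}(δ_j⁻¹)·ι_{f_{b,j}}(v_j⁻¹).

Thus w_0 is a product of elements of V and of 2K further factors, one involving δ_j and one involving δ_j⁻¹ for each j. Let ŵ ∈ V be the result of deleting these 2K factors.

Follow the embedding h_j cyclically through the remaining factors, starting at the beginning of window j.

1. The factor v_j takes it to h_{j+1}.
2. The factor z_{j+1} takes it to m_{j+1}h_{j+1}.
3. It travels as f_{a,j}h_{j+1} until window b(j), where it becomes f_{b,j}h_j.
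4. It continues as f_{a,j}h_j and arrives at m_jh_j.
5. The factor z_j returns it to h_j.

So it closes up after exactly one turn. The K embeddings obtained in this way have disjoint images at all times.

The deleted factors involving δ_j and δ_j⁻¹ are both copies along the j-th embedding. Move them to the beginning of w_0. They become ι_{g_j}(δ_j) and ι_{g_j}(δ_j⁻¹), where g_j is the position of that embedding at the beginning. Factors belonging to different j commute, so all of them cancel. Hence

**w_0 = ŵ.**

At each moment, the complement of the K images is a disjoint union of cylinders f_{a,j}f_{i,k}. Here i = j+1 before the factor ι_{f_{b,j}}(v_j⁻¹) is applied along trajectory j, and i = j afterwards. Every factor of ŵ carries these cylinders to the next such collection by prefix replacements.

So ŵ fixes the images of the g_j pointwise and permutes finitely many remaining cylinders. At the beginning of w_0, those cylinders lie in B.

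This permutation depends only on the words f_{a,j} and on the schedule. In particular it does not depend on π_1 or π_2. Every permutation of a finite set is a product of two permutations of order at most two. We can therefore choose π_1 and π_2, supported in B, with π_2π_1 = ŵ⁻¹.

Then w = 1 in Γ(t′), so some finite part of t′ containing t kills w. Since η in Lemma 12 was arbitrary, Theorem 7 follows. This completes the proof of Theorem 1. ∎
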